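\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\vof}[1]{{\boldsymbol #1}}
\newcommand{\eps}{\varepsilon}
\def\dd{{\,{\rm d}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Descartes}{Descartes' Rule}
\newtheorem*{Decoupling}{Decoupling Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Forgetting a variable]{Forgetting a Variable:\\ A local-field approach to paucity in Vinogradov systems}
\author{Claude}
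\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the system of equations $x_1^d+\dots+x_s^d=y_1^d+\dots+y_s^d$, where $d$ runs over any $k$ distinct positive integers. We prove that when $s\le (k-1)^2/4$, all but $O(X^{s-1/(2k)+\eps})$ of its solutions in $[1,X]$ are diagonal. For the Vinogradov system, paucity of non-diagonal solutions was known only for $s\le k+1$. Our range has the correct order of magnitude and is asymptotically half of the conjectured one. The proof replaces solutions by $p$-adic near-solutions in one variable fewer, and shows that near-solutions cluster around products of smaller Vinogradov varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Fix integers $1\le d_1<\dots<d_k$, and let $J_s(X)$ be the number of solutions of
\begin{equation}\label{eq:system}
x_1^{d}+\dots+x_s^{d}=y_1^{d}+\dots+y_s^{d}\qquad (d=d_1,\dots,d_k)
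\end{equation}
in integers $1\le x_i,y_i\le X$. The case $\vof d=(1,\dots,k)$ is the Vinogradov system. A solution is \emph{diagonal} if $\vof y$ is a permutation of $\vof x$, and there are $T_s(X)=s!X^s+O(X^{s-1})$ of these. For $s\le k(k+1)/2$ one has $J_s(X)\ll X^{s+\eps}$. This is due to Wooley \cite{W:cubic} and Bourgain, Demeter and Guth \cite{BDG} for the Vinogradov system, and to Wooley \cite[Corollary~1.2]{W:NEC} in general. Such a bound cannot tell the diagonal solutions from the others, and it leaves a basic question unanswered: \emph{below the critical exponent, are almost all solutions diagonal?}

For the Vinogradov system, the \emph{paucity conjecture} asserts that
\begin{equation}\label{eq:paucity}
J_s(X)=T_s(X)+o(X^s)
\end{equation}
whenever $s<k(k+1)/2$; see \cite[(1.3)]{W:paucity} and \cite{BH}. The lower bound $J_s(X)\gg X^{2s-k(k+1)/2}$ shows that \eqref{eq:paucity} fails for this system when $s>k(k+1)/2$.

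When $s\le k$, every solution of \eqref{eq:system} is diagonal \cite{Steinig}. When $s=k+1$, multiplicative identities give \eqref{eq:paucity} for special exponents. Vaughan and Wooley \cite{VW} treated the Vinogradov system in this way. Consecutive odd exponents are treated in \cite{BR,W:BR}, and Vinogradov systems with one equation of large degree removed are treated in \cite{VW,W:paucity}. For general exponents, such identities give only the `quasi-paucity' bound $J_{k+1}(X)\ll X^{k+1+\eps}$ of \cite{W:symmetric,PW}. The determinant method of Salberger and Wooley \cite{SW} permits larger $s$, but it needs very large exponents, namely $d_k\ge 2s-1$ and $d_1\cdots d_k\ge(2s-k)^{4s-2k}$. To our knowledge, no case of \eqref{eq:paucity} with $s\ge k+2$ has been proved for the Vinogradov system.

\subsection{An indication of our results}

Our main theorem involves several parameters and is stated in Section~\ref{section:setup}. Its principal consequence is the following.

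\begin{theorem}\label{theorem:paucity}
Let $d_1,\dots,d_k$ be distinct positive integers, and suppose that $1\le s\le (k-1)^2/4$. Then for every $\eps>0$ we have
\[
J_s(X)=T_s(X)+O\big(X^{s-\frac1{2k}+\eps}\big).
\]
\end{theorem}

Thus the largest $s$ for which the Vinogradov system has paucity is of order $k^2$. For every $k\ge7$ and every choice of exponents, the theorem settles the cases $s=k+1$ and $s=k+2$. For instance, Wooley \cite[\S5]{W:paucity} asks for paucity in the system with exponents $2,3,\dots,s$ when $s\ge4$, and Theorem~\ref{theorem:paucity} supplies it for all $s\ge 8$. We do not prove the whole of the paucity conjecture: our range is asymptotically its lower half, and Theorem~\ref{theorem:paucity} says nothing new for $k\le6$.

We also obtain the following extensions:
\begin{itemize}
\item Theorem~\ref{theorem:main} allows arbitrary non-zero coefficients and right-hand sides;
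\item Theorem~\ref{theorem:savings} saves a power of $X$ whose exponent is of order $k^2/s$ when $s>k$ is at most a small multiple of $k^2$, and it applies to thin sets of integers;
\item Theorem~\ref{theorem:inhomogeneous} beats square-root cancellation for every inhomogeneous version of \eqref{eq:system}.
\end{itemize}

\subsection{Overview of our approach: Near-solutions and special subvarieties}

Our approach resembles the work of Biggs, Brandes and Hughes \cite{BBH} on square functions. They eliminate a variable from a system of approximate equations over a local field, and show that the near-solutions accumulate on special subvarieties. These are located by Wooley's second order differencing polynomial, whose real zeros they control with Rolle's Theorem. Here we count exact solutions.

Suppose that the variables in \eqref{eq:system} are distinct. We forget the smallest one, and remember only its residue modulo a prime power $q$. The other $2s-1$ variables determine it, and they form a $p$-adic near-solution. If square-root cancellation holds for these near-solutions, then the number of solutions is at most about $qX^{s-1/2}$. This is smaller than $X^s$ as soon as $q<X^{1/2}$. The difficulty is that so small a modulus leaves only weak congruences.

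To handle them, we use H\"older's inequality to gather the variables into blocks, each confined to one residue class. Our main proposition says that a near-solution then lies close to the subvariety on which \emph{each block separately} solves a Vinogradov system of lower degree. We may therefore decouple the blocks independently. Two blocks of degree about $k/2$ accommodate about $k^2/8$ pairs of variables each, which accounts for the range in Theorem~\ref{theorem:paucity}.

The part of the differencing polynomial is played by certain interpolation determinants. As \cite{BBH} emphasizes, Rolle's Theorem is not available over $\Q_p$. We apply it over $\R$ to show that our determinants are non-zero integers, and only then choose $p$.

Several ingredients have earlier sources. Extracting congruences from a variable in a residue class, for a prime that avoids a discriminant, goes back to Linnik \cite{Linnik} and Karatsuba \cite{Karatsuba}. Applying a mean value theorem of lower degree to such congruences is the basis of nested efficient congruencing \cite{W:NEC}, from which we take our one deep input. Iterating a decoupling inequality along improving Taylor approximations is a device of Pramanik and Seeger \cite{PS}, used also in \cite{W:NEC}. Our count of zeros is of a kind familiar in lacunary interpolation \cite{AS}.

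\subsection{Outline of the paper}

Section~\ref{section:setup} fixes notation and states the main theorem. Section~\ref{section:prop} proves the main proposition, and Section~\ref{section:proof} deduces the main theorem from it. In Section~\ref{section:blocks} we choose the parameters and prove Theorem~\ref{theorem:paucity} and its variants. Section~\ref{section:limits} explains why the method stops halfway.

\section{Set-up for diagonal systems}\label{section:setup}

Throughout, $X$ is large and $\cA$ is a non-empty set of integers in $[1,X]$. We put
\[
\gamma(T):=(T^{d_1},\dots,T^{d_k}),\qquad e(t):=e^{2\pi it},\qquad t_+:=\max\{t,0\}.
\]
For a polynomial $P$ we write $P^{[v]}:=P^{(v)}/v!$, which has integer coefficients whenever $P$ does. Implicit constants may depend on $\eps$, on the exponents and coefficients of the system, and on the parameters of Section~\ref{section:statement}. They never depend on $\cA$ or on the right-hand side $\vof h$.

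\subsection{Solutions with distinct variables}

Given non-zero integers $c_1,\dots,c_n$ and $\vof h\in\Z^k$, let $N(\cA;\vof c,\vof h)$ be the number of solutions of
\begin{equation}\label{eq:general}
c_1\gamma(x_1)+\dots+c_n\gamma(x_n)=\vof h,\qquad x_1<\dots<x_n,\quad x_i\in\cA.
\end{equation}
We need the following weak form of the rule of signs.

\begin{Descartes}
A non-zero real polynomial with $\tau$ monomials has at most $\tau-1$ positive zeros, counted with multiplicity.
\end{Descartes}

It follows that $\det(t_i^{d_l})_{1\le i,l\le n}\ne0$ whenever $n\le k$ and $t_1,\dots,t_n$ are distinct and positive. In particular, $\gamma(t_1),\dots,\gamma(t_n)$ are linearly independent. Also, for $n\le k$ the first $n$ equations in \eqref{eq:general} have non-zero Jacobian at each solution, so B\'ezout's theorem applies. Hence
\begin{equation}\label{eq:few}
N(\cA;\vof c,\vof 0)=0\quad\text{and}\quad N(\cA;\vof c,\vof h)\le d_1\cdots d_n\qquad(1\le n\le k).
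\end{equation}

\subsection{Near-solutions}

For a prime power $q$ and $\vof a\in\Z^j$, let $\Lambda=\Lambda(\vof a,q)$ be the subgroup of $\Z^k$ generated by the vectors
\[
q^v\gamma^{[v]}(a_\nu)\qquad(v\ge1,\ 1\le\nu\le j).
\]
By Taylor's formula,
\begin{equation}\label{eq:forget}
x\equiv a_\nu \pmod q\quad\Longrightarrow\quad\gamma(x)-\gamma(a_\nu)\in\Lambda.
\end{equation}
By a near-solution we mean a solution modulo $\Lambda$. Let $\Omega\subset(\R/\Z)^k$ be the annihilator of $\Lambda$, equipped with its Haar probability measure. For $\vof y\in\Z^k$, the integral $\int_\Omega e(\vof\alpha\cdot\vof y)\dd\vof\alpha$ is $1$ if $\vof y\in\Lambda$, and $0$ otherwise.

\subsection{Decoupling over $\Q_p$}

We use the following result of Wooley \cite[Theorem~3.1 and Corollary~3.2]{W:NEC}. It is the case $\varphi_i(t)=t^i$, $B=rb$ of his statement, and is a form of decoupling for the moment curve over $\Q_p$.

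\begin{Decoupling}
Let $r\ge1$ and $u=r(r+1)/2$, let $p>r$ be prime, and let $\eta>0$. Suppose that $b\ge1$ is an integer, that $Y\subset\Z$ is finite and non-empty, and that $|\omega_y|=1$ for $y\in Y$. For $Y'\subset Y$ put
\[
F_{Y'}(\vof\beta):=\sum_{y\in Y'}\omega_y\,e\Big(\frac{\beta_1y+\dots+\beta_ry^r}{p^{rb}}\Big).
\]
Then, with $\E_{\vof\beta}$ denoting the average over $\vof\beta\in(\Z/p^{rb}\Z)^r$, we have
\[
\E_{\vof\beta}|F_Y(\vof\beta)|^{2u}\ll_{p,r,\eta} p^{\eta rb}\sum_{Y'}\Big(\frac{|Y|}{|Y'|}\Big)^{u-1}\E_{\vof\beta}|F_{Y'}(\vof\beta)|^{2u},
\]
where $Y'$ runs over the non-empty intersections of $Y$ with residue classes modulo $p^b$.
\end{Decoupling}

\subsection{Statement of the main theorem}\label{section:statement}

We shall forget $j$ variables, remember their residues to a modulus of size about $X^\theta$, and gather the rest into $m$ blocks of degrees $r_1,\dots,r_m$. Accordingly, consider an integer $1\le j\le k/2$, a real number $0<\theta\le1/2$, and integers $r_1\ge\dots\ge r_m\ge1$. Put
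\[
R:=r_1,\qquad u_i:=\tfrac12r_i(r_i+1),\qquad U:=u_1+\dots+u_m,\qquad w_l:=\lceil l/\theta\rceil.
\]
We call $(j,\theta,\vof r)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
j(w_l-1)+\sum_{i=1}^m(r_i-l+1)_+\le k\qquad(1\le l\le R).
\end{equation}
Since $w_l\ge2l$, the case $l=1$ shows that $j+m\le k$ and $R<k$.

\begin{theorem}\label{theorem:main}
Let $(j,\theta,\vof r)$ be admissible, and suppose that $k<n\le j+2U$. Then for all non-zero integers $c_1,\dots,c_n$ and all $\eps>0$, we have
\[
N(\cA;\vof c,\vof h)\ll X^{j\theta+\eps}|\cA|^{(n-j)/2},
\]
uniformly in $\vof h\in\Z^k$ and $\cA\subset[1,X]$.
\end{theorem}

\begin{remark}
When $\cA$ is the whole interval and $\theta<1/2$, this is smaller than the square-root bound $X^{n/2}$ by a power of $X$. It is therefore essential that the variables in \eqref{eq:general} are distinct. This hypothesis enters mainly through Lemma~\ref{lemma:Rolle}.
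\end{remark}

\section{The main proposition}\label{section:prop}

Fix an admissible triple $(j,\theta,\vof r)$. For $1\le l\le R$, let $t_l\ge0$ be the difference between the two sides of \eqref{eq:admissible}. Given $\vof a=(a_1,\dots,a_j)$ and $\vof z=(z_1,\dots,z_m)$, consider the following $k$ linear functionals of a polynomial $P$:
\begin{align}
&P^{[v]}(a_\nu)&&(1\le\nu\le j,\ 1\le v<w_l),\label{eq:fun1}\\
&P^{[v]}(z_i)&&(1\le i\le m,\ l\le v\le r_i),\label{eq:fun2}\\
&P^{[v]}(z_1)&&(R<v\le R+t_l).\label{eq:fun3}
\end{align}
The last group serves only to bring the total up to $k$. Let $\Delta_l(\vof a,\vof z)\in\Z[\vof a,\vof z]$ be the determinant of the matrix obtained by applying these functionals to $T^{d_1},\dots,T^{d_k}$.

\begin{remark}
Take $\gamma(T)=(T,\phi(T))$, $j=m=R=1$ and $\theta=1/2$. Then
\[
\Delta_1(a,z)=\phi'(z)-\phi'(a)=(z-a)\psi_\phi(a,z,a),
\]
where $\psi_\phi$ is the second order differencing polynomial studied in \cite{BBH}.
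\end{remark}

Fix a small $\eta>0$ and a prime $p>k$. In this section and the next, implicit constants may also depend on $\eta$ and $p$, and $X$ is large in terms of both. Let $g$ be the least integer with $p^g>X^\eta$, and let $q$ be the least power of $p$ exceeding $X^{\theta+\eta}$. Then $p^g\mid q$. Since $q^{w_l}>X^{l+2\eta}$ and $p^g\le pX^\eta$, we have
\begin{equation}\label{eq:size}
q^{w_l}>2Up^gX^l\qquad(1\le l\le R).
\end{equation}
We say that $(\vof a,\vof z)\in\Z^j\times\Z^m$ is \emph{regular} if $p^g\nmid\Delta_l(\vof a,\vof z)$ for $1\le l\le R$. This property depends only on $\vof a$ and $\vof z$ modulo $p^g$.

Let $\kappa_1,\dots,\kappa_m$ be integers coprime to $p$. We study the near-solutions
\begin{equation}\label{eq:near}
\sum_{i=1}^m\kappa_i\sum_{t=1}^{u_i}\big(\gamma(x_{i,t})-\gamma(y_{i,t})\big)\in\Lambda(\vof a,q).
\end{equation}
The variables with first index $i$ form the $i$th block.

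\begin{proposition}\label{prop:split}
Let $(\vof a,\vof z)$ be regular with $1\le z_i\le X$. Let $h_1,\dots,h_m$ be positive integers, and put $H:=\min_i(r_i+1)h_i$. Suppose that integers $1\le x_{i,t},y_{i,t}\le X$ satisfy \eqref{eq:near} and
\[
x_{i,t}\equiv y_{i,t}\equiv z_i\pmod{p^{h_i}}.
\]
Define
\[
\sigma_{i,v}:=\sum_{t=1}^{u_i}\big((x_{i,t}-z_i)^v-(y_{i,t}-z_i)^v\big).
\]
Then $p^H$ divides $p^g\sigma_{i,v}$ whenever $1\le i\le m$ and $1\le v\le r_i$.
\end{proposition}

The idea is that a power sum of low degree which is divisible by a large modulus must vanish. It then no longer has to be eliminated, and this frees enough equations to increase the modulus.

\begin{proof}
There is nothing to prove if $\sigma_{i,v}=0$ for all $i$ and all $1\le v\le r_i$. Otherwise, let $l\ge1$ be the least integer for which there is an index $i_0$ with $l\le r_{i_0}$ and $\sigma_{i_0,l}\neq0$.

Fix $i$ and $v$ with $l\le v\le r_i$. By Cramer's rule there is a vector $\vof\rho\in\Z^k$ such that $P:=\vof\rho\cdot\gamma$ satisfies
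\[
P^{[v]}(z_i)=\Delta_l(\vof a,\vof z),
\]
while the other $k-1$ functionals in \eqref{eq:fun1}--\eqref{eq:fun3} vanish at $P$. The scalar product of $\vof\rho$ with a generator of $\Lambda$ is $q^{v'}P^{[v']}(a_\nu)$, and this is zero when $v'<w_l$. Hence $\vof\rho\cdot\Lambda\subset q^{w_l}\Z$. Taking the scalar product of \eqref{eq:near} with $\vof\rho$, and expanding $P$ about $z_{i'}$ in the block with index $i'$, we obtain
\begin{equation}\label{eq:expand}
\sum_{i'=1}^m\kappa_{i'}\sum_{v'\ge1}P^{[v']}(z_{i'})\,\sigma_{i',v'}\equiv0\pmod{q^{w_l}}.
\end{equation}

There are three kinds of terms in \eqref{eq:expand}. If $v'>r_{i'}$, then $\sigma_{i',v'}$ is divisible by $p^{v'h_{i'}}$, and hence by $p^H$. If $v'\le r_{i'}$ and $v'<l$, then $\sigma_{i',v'}=0$ by the choice of $l$. If $l\le v'\le r_{i'}$, then $P^{[v']}(z_{i'})=0$ unless $(i',v')=(i,v)$. Therefore $\kappa_i\Delta_l(\vof a,\vof z)\sigma_{i,v}$ is divisible by
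\[
Q:=\min\{p^H,q^{w_l}\},
\]
which is a power of $p$. Since $p\nmid\kappa_i$ and $p^g\nmid\Delta_l(\vof a,\vof z)$, we deduce that
\begin{equation}\label{eq:divides}
Q\mid p^g\sigma_{i,v}\qquad(1\le i\le m,\ l\le v\le r_i).
\end{equation}

Now apply \eqref{eq:divides} to the non-zero integer $\sigma_{i_0,l}$. By \eqref{eq:size},
\[
Q\le p^g|\sigma_{i_0,l}|\le2Up^gX^l<q^{w_l}.
\]
Thus $Q=p^H$, and \eqref{eq:divides} gives the conclusion for $v\ge l$. The sums with $v<l$ and $v\le r_i$ are zero.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}\label{section:proof}

We first use Proposition~\ref{prop:split} to count near-solutions. We then show that every solution of \eqref{eq:general} is regular for one of boundedly many primes, and combine the two facts.

\subsection{Counting near-solutions}

Fix $\vof a$ and $\vof\kappa$. For sets of integers $A_1,\dots,A_m\subset[1,X]$, let $K(\vof A)$ be the number of solutions of \eqref{eq:near} with $x_{i,t},y_{i,t}\in A_i$. By orthogonality,
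\begin{equation}\label{eq:K}
K(\vof A)=\int_\Omega\prod_{i=1}^m\Big|\sum_{x\in A_i}e\big(\kappa_i\vof\alpha\cdot\gamma(x)\big)\Big|^{2u_i}\dd\vof\alpha.
\end{equation}

\begin{lemma}\label{lemma:mean}
Suppose that $(\vof a,\vof\xi)$ is regular, and that $A_i\subset[1,X]\cap(\xi_i+p^g\Z)$ for each $i$. Then, with $C_0:=(4RU+m)R!$, we have
\[
K(\vof A)\ll X^{C_0\eta}\prod_{i=1}^m|A_i|^{u_i},
\]
uniformly in $\vof a$, $\vof\xi$ and $\vof A$.
\end{lemma}

\begin{proof}
Put $G:=R!\,g$ and $b_i:=G/r_i$, so that $b_i$ is a positive multiple of $g$. For an integer $\lambda\ge1$, say that $\vof A$ has \emph{level} $\lambda$ if each $A_i$ is a non-empty subset of $[1,X]\cap(\xi_i+p^g\Z)$ contained in one residue class modulo $p^{\lambda b_i}$. Let $\cK_\lambda$ be the maximum of $K(\vof A)\prod_i|A_i|^{-u_i}$ over all $\vof A$ of level $\lambda$. If $\lambda\ge1/\eta$, then $p^{\lambda b_i}>X$, so each $A_i$ is a single point and $\cK_\lambda=1$. We claim that
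\begin{equation}\label{eq:step}
\cK_\lambda\ll p^{m\eta G}\,\cK_{\lambda+1}\qquad(\lambda\ge2R).
\end{equation}

Let $\vof A$ have level $\lambda\ge2R$. Choose $z_i\in A_i$ and put $h_i:=\lambda b_i$. Then $(\vof a,\vof z)$ is regular, so Proposition~\ref{prop:split} applies to every solution counted by $K(\vof A)$, with
\[
H-g=\lambda G+\lambda G/R-g\ge(\lambda+1)G.
\]
Since $vh_i\le\lambda G$ for $v\le r_i$, every such solution satisfies
\begin{equation}\label{eq:free}
p^{-vh_i}\sigma_{i,v}\equiv0\pmod{p^G}\qquad(1\le i\le m,\ 1\le v\le r_i).
\end{equation}
We may therefore impose \eqref{eq:free} without changing the count. Writing $A_i=z_i+p^{h_i}Y_i$, we find that
\[
K(\vof A)=\int_\Omega\prod_{i=1}^m\E_{\vof\beta}\Big|\sum_{y\in Y_i}\omega_{i,y}(\vof\alpha)\,e\Big(\frac{\beta_1y+\dots+\beta_{r_i}y^{r_i}}{p^G}\Big)\Big|^{2u_i}\dd\vof\alpha,
\]
where $\omega_{i,y}(\vof\alpha):=e(\kappa_i\vof\alpha\cdot\gamma(z_i+p^{h_i}y))$ and the $i$th average is over $(\Z/p^G\Z)^{r_i}$.

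For each fixed $\vof\alpha$, apply the Decoupling Theorem to the $i$th factor with $r=r_i$ and $b=b_i$. This divides $A_i$ into its non-empty intersections $A_i'$ with residue classes modulo $p^{(\lambda+1)b_i}$. After multiplying out and integrating over $\Omega$, the integral attached to $\vof A'$ counts those solutions of \eqref{eq:near} in $\vof A'$ which also satisfy \eqref{eq:free}. It is thus at most $K(\vof A')$. As $\vof A'$ has level $\lambda+1$, we obtain
\[
K(\vof A)\ll p^{m\eta G}\,\cK_{\lambda+1}\prod_{i=1}^m\sum_{A_i'}\Big(\frac{|A_i|}{|A_i'|}\Big)^{u_i-1}|A_i'|^{u_i}
=p^{m\eta G}\,\cK_{\lambda+1}\prod_{i=1}^m|A_i|^{u_i}.
\]
This proves \eqref{eq:step}. Applying it at most $1/\eta$ times gives $\cK_{2R}\ll p^{mG}$.

Finally, let $\vof A$ be as in the lemma. Split each $A_i$ into at most $p^{2RG}$ classes modulo $p^{2Rb_i}$, and apply H\"older's inequality to each sum in \eqref{eq:K}. This yields
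\[
K(\vof A)\le p^{4RUG}\,\cK_{2R}\prod_{i=1}^m|A_i|^{u_i}.
\]
The lemma follows, since $p^G\ll X^{R!\eta}$.
\end{proof}

\subsection{Rolle's Theorem and the determinants}

\begin{lemma}\label{lemma:Rolle}
Let $0<a_1<\dots<a_j$, and let $z_1,\dots,z_m$ be distinct real numbers exceeding $a_j$. Then $\Delta_l(\vof a,\vof z)\ne0$ for $1\le l\le R$.
\end{lemma}

\begin{proof}
Suppose not. Then all the functionals \eqref{eq:fun1}--\eqref{eq:fun3} vanish at some non-zero real linear combination $P$ of $T^{d_1},\dots,T^{d_k}$. For a non-zero polynomial $F$, let $\tau(F)$ be its number of monomials, and let $Z(F)$ be its number of zeros in $(0,a_j]$, counted with multiplicity.

As $P$ is not constant, $P'$ is non-zero, and \eqref{eq:fun1} gives $Z(P')\ge j(w_l-1)\ge l$. Hence $\deg P>l$, so none of $P',\dots,P^{(l)}$ is constant. Moreover,
\[
\tau(P')-Z(P')\le k-j(w_l-1).
\]

Differentiating a non-constant polynomial $F$ does not increase $\tau-Z$. Indeed, if $F(0)\ne0$, then $\tau(F')=\tau(F)-1$, and $Z(F')\ge Z(F)-1$ by Rolle's Theorem. If $F(0)=0$, then $\tau(F')=\tau(F)$, and Rolle's Theorem on $[0,a_j]$ gives $Z(F')\ge Z(F)$. Consequently,
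\[
\tau(P^{(l)})\le Z(P^{(l)})+k-j(w_l-1).
\]
By \eqref{eq:fun2} and \eqref{eq:fun3}, however, $P^{(l)}$ has at least
\[
t_l+\sum_{i=1}^m(r_i-l+1)_+=k-j(w_l-1)
\]
further zeros at the points $z_i>a_j$, counted with multiplicity. It therefore has at least $\tau(P^{(l)})$ positive zeros, contrary to Descartes' Rule.
\end{proof}

\begin{remark}
The ordering matters. Take $\vof d=(1,\dots,7)$, $j=2$, $\theta=1/2$ and $\vof r=(2)$. The polynomial with $P(0)=0$ and $P'(T)=(T-a_1)^3(T-a_2)^3$ shows that $\Delta_2$ vanishes on the plane $2z=a_1+a_2$. This is why we forget the \emph{smallest} variables.
\end{remark}

\subsection{Forgetting the smallest variables}

We now prove Theorem~\ref{theorem:main}. Put $n':=n-j$, so that $m<n'\le2U$. For a solution $\vof x$ of \eqref{eq:general}, define
\[
\Delta(\vof x):=\prod_{l=1}^R\prod_\iota\Delta_l\big((x_1,\dots,x_j),(x_{\iota(1)},\dots,x_{\iota(m)})\big),
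\]
where $\iota$ runs over the injections from $\{1,\dots,m\}$ to $\{j+1,\dots,n\}$. By Lemma~\ref{lemma:Rolle}, this is a non-zero integer. Also $|\Delta(\vof x)|\le X^{C_1}$ for some $C_1>0$ independent of $\eta$.

Fix a set of $\lceil C_1/\eta\rceil$ primes, all exceeding $k$ and $\max_i|c_i|$. This set does not depend on $X$. Each of its primes $p$ has its own $g$ and $q$, and the product of the numbers $p^g$ exceeds $X^{C_1}$. Hence every solution satisfies $p^g\nmid\Delta(\vof x)$ for at least one of them. It suffices to fix $p$ and count the solutions with this property.

Sort these solutions according to the residues
\[
x_\nu\equiv a_\nu\pmod q\quad(1\le\nu\le j),\qquad x_i\equiv\xi_i\pmod{p^g}\quad(j<i\le n).
\]
There are at most $q^jp^{gn'}\ll X^{j\theta+n\eta}$ classes. Fix a non-empty one, and let $N_0$ be the number of solutions in it. Since $p^g\mid q$, the pair $(\vof a,(\xi_{\iota(1)},\dots,\xi_{\iota(m)}))$ is regular for every injection $\iota$.

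The variables $x_{j+1},\dots,x_n$ determine $\sum_{\nu\le j}c_\nu\gamma(x_\nu)$. This sum determines $x_1<\dots<x_j$, because $2j\le k$ and the values of $\gamma$ at any $k$ distinct positive points are linearly independent. Further, \eqref{eq:forget} shows that
\[
\sum_{i>j}c_i\gamma(x_i)\in\vof h-\sum_{\nu\le j}c_\nu\gamma(a_\nu)+\Lambda(\vof a,q).
\]
Orthogonality and the triangle inequality therefore give
\begin{equation}\label{eq:N0}
N_0\le|\cA|^{n'/2}\int_\Omega\prod_{i=j+1}^nf_i(\vof\alpha)\dd\vof\alpha,
\end{equation}
where
\[
f_i(\vof\alpha):=|\cA|^{-1/2}\Big|\sum_{x\in\cA\cap(\xi_i+p^g\Z)}e\big(c_i\vof\alpha\cdot\gamma(x)\big)\Big|.
\]

It remains to form the blocks. For $1\le t\le n'$, let $\iota_t(i)$ be the element of $\{j+1,\dots,n\}$ congruent to $i+t$ modulo $n'$. Each $\iota_t$ is injective on $\{1,\dots,m\}$. Put
\[
\Phi_t:=\prod_{i=1}^mf_{\iota_t(i)}^{2u_i},\qquad\text{so that}\qquad\prod_{t=1}^{n'}\Phi_t=\prod_{i=j+1}^nf_i^{2U}.
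\]
Lemma~\ref{lemma:mean}, with $\kappa_i=c_{\iota_t(i)}$, shows that $\int_\Omega\Phi_t\dd\vof\alpha\ll X^{C_0\eta}$. Since $n'\le2U$ and $\Omega$ has measure $1$, H\"older's inequality yields
\[
\int_\Omega\prod_{i=j+1}^nf_i\dd\vof\alpha\le\prod_{t=1}^{n'}\Big(\int_\Omega\Phi_t\dd\vof\alpha\Big)^{1/(2U)}\ll X^{C_0\eta}.
\]
We insert this into \eqref{eq:N0} and sum over the classes and the primes. The result is
\[
N(\cA;\vof c,\vof h)\ll X^{j\theta+(n+C_0)\eta}|\cA|^{(n-j)/2},
\]
and the theorem follows on taking $\eta\le\eps/(n+C_0)$. \qed

\section{Choosing the blocks}\label{section:blocks}

Let $J_s^*(\cA;\vof h)$ be the number of solutions of
\[
\sum_{i=1}^s\big(\gamma(x_i)-\gamma(y_i)\big)=\vof h,\qquad x_i,y_i\in\cA,
\]
in which $\vof y$ is not a permutation of $\vof x$. When $\vof h\neq\vof0$, this counts all solutions. We write $J_s^*(X;\vof h)$ when $\cA$ is the whole interval, so that $J_s^*(X;\vof0)=J_s(X)-T_s(X)$.

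\begin{corollary}\label{cor:repeated}
If $(j,\theta,\vof r)$ is admissible and $2s\le j+2U$, then
\[
J_s^*(\cA;\vof0)\ll X^{j\theta+\eps}|\cA|^{s-j/2}
\qquad\text{and}\qquad
J_s^*(\cA;\vof h)\ll X^{j\theta+\eps}|\cA|^{s-j/2}+|\cA|^{s-1}.
\]
\end{corollary}

\begin{proof}
Given a solution, cancel pairs $x_i=y_{i'}$ for as long as possible, and then collect equal variables. If $t$ pairs were cancelled, what remains is a solution of \eqref{eq:general} with $2\le n\le2s-2t$ and $0<|c_i|\le s$. Together with $\vof c$ and the $t$ cancelled values, it determines the original solution up to $O(1)$ permutations. Hence
\[
J_s^*(\cA;\vof h)\ll\max_{2\le n\le2s}\ \max_{0<|c_i|\le s}|\cA|^{s-n/2}N(\cA;\vof c,\vof h).
\]
Now use \eqref{eq:few} when $n\le k$, and Theorem~\ref{theorem:main} when $n>k$.
\end{proof}

\subsection{The proof of Theorem~\ref{theorem:paucity}}\label{section:two}

If $k\le3$, then $s=1$ and every solution is diagonal. Suppose that $k\ge4$. We forget one variable and use two blocks:
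\[
j=1,\qquad r_1=R=\Big\lfloor\frac{k-1}2\Big\rfloor,\qquad r_2=\Big\lfloor\frac{k-2}2\Big\rfloor,\qquad\theta=\frac R{2R+1}.
\]
For $1\le l\le R$ we have $w_l=\lceil2l+l/R\rceil=2l+1$ and $l\le r_2+1$. Since $r_1+r_2=k-2$, the left side of \eqref{eq:admissible} is
\[
2l+(r_1-l+1)+(r_2-l+1)=k.
\]
The triple is therefore admissible. We have $U=(k-1)^2/4$ for odd $k$ and $U=k(k-2)/4$ for even $k$, so $U=\lfloor(k-1)^2/4\rfloor\ge s$. Finally,
\[
\frac12-\theta=\frac1{4R+2}\ge\frac1{2k}.
\]
The theorem now follows from Corollary~\ref{cor:repeated}. \qed

\subsection{Larger savings and thin sets}

For smaller $s$ we can afford to forget more variables, or to remember less about each.

\begin{theorem}\label{theorem:savings}
Let $j\ge1$ and $w\ge2$ be integers with $k+j\ge2jw$, and suppose that
\[
2s\le\frac{(k+j)^2}{jw}-k.
\]
Then $J_s^*(\cA;\vof0)\ll X^{j/w+\eps}|\cA|^{s-j/2}$ for every $\cA\subset[1,X]$.
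\end{theorem}

\begin{proof}
Take $\theta=1/w$ and $m=jw$. The hypothesis gives $j\le k/3$ and $k+j-m\ge m$. We may thus choose positive integers $r_1\ge\dots\ge r_m\ge r_1-1$ with sum $k+j-m$. For $1\le l\le R$, the left side of \eqref{eq:admissible} equals
\[
j(wl-1)+(k+j-m)-m(l-1)=k.
\]
By the Cauchy--Schwarz inequality,
\[
j+2U\ge j+\frac{(k+j-m)^2}m+(k+j-m)=\frac{(k+j)^2}{jw}-k.
\]
Hence Corollary~\ref{cor:repeated} applies.
\end{proof}

Taking $w=4$, we find that
\[
J_s(X)=T_s(X)+O(X^{s-j/4+\eps})\qquad\text{when}\quad k\ge7j\quad\text{and}\quad s\le\frac{(k-j)^2}{8j}.
\]
Taking $j=1$ instead, suppose that $k\ge2w-1$, that $2s\le(k+1)^2/w-k$, and that $\delta>2/w$. Then almost all solutions of \eqref{eq:system} are diagonal in every set $\cA\subset[1,X]$ with at least $X^\delta$ elements.

\subsection{An inhomogeneous version}

For the Vinogradov system with right-hand side $\vof h$, Brandes and Hughes \cite{BH} saved a power of $X$ over $X^s$ throughout the subcritical range, and Wooley \cite{W:inhom} sharpened their estimates. These arguments use translation invariance and require that $h_l\ne0$ for some $l<k$. In our shorter range, neither is needed.

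\begin{theorem}\label{theorem:inhomogeneous}
Let $k\ge4$ and $s\le(k-1)^2/4$. Then, uniformly in $\vof h\ne\vof0$, we have
\[
J_s^*(X;\vof h)\ll X^{s-\frac1{2k}+\eps}.
\]
If $k\ge35$ and $s\le(k-5)^2/40$, then $J_s^*(X;\vof h)\ll X^{s-1}$.
\end{theorem}

\begin{proof}
Apply the second bound in Corollary~\ref{cor:repeated}. For the first claim, use the triple of Section~\ref{section:two}. For the second, use the triple in the proof of Theorem~\ref{theorem:savings} with $j=5$ and $w=4$, which gives the bound $X^{s-5/4+\eps}+X^{s-1}$.
\end{proof}

The bound $X^{s-1}$ is sharp, as one sees by taking $\vof h=\gamma(2)-\gamma(1)$. For the Vinogradov system with $s=k=3$, it was obtained up to a factor $X^\eps$ by Brandes and Wooley \cite[Corollary~1.2]{BW}.

\section{The other half of the range}\label{section:limits}

The paucity conjecture remains open for
\[
\max\{k+1,(k-1)^2/4\}<s<k(k+1)/2.
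\]
A better choice of blocks cannot close this gap. Consider the Vinogradov system with $j=1$. The vectors $\gamma^{[1]}(a),\dots,\gamma^{[k]}(a)$ form a unitriangular basis of $\Z^k$, so $\Omega$ has exactly $q^{k(k+1)/2}$ elements. The contribution of $\vof\alpha=\vof0$ to \eqref{eq:K} gives
\[
K(\vof A)\ge q^{-k(k+1)/2}\prod_{i=1}^m|A_i|^{2u_i}.
\]
Take each $A_i$ to be a whole residue class modulo $p^g$ in $[1,X]$, and let $\eta$ tend to zero. An estimate of the shape in Lemma~\ref{lemma:mean} then forces $U\le\theta k(k+1)/2$, whatever the exponents $u_i$ may be.

To deduce paucity from such an estimate, we need $\theta<1/2$ and $2s-1\le2U$. These conditions imply that $s\le k(k+1)/4$. The range in Theorem~\ref{theorem:paucity} is therefore within $3k/4$ of the limit of this argument, and the upper half of the conjecture will require a further idea.

\end{document}
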